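\documentclass[oneside]{amsart}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage{hyperref}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\FillRad}{FillRad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title[Approximations of Rips Filtrations]{Quasi-Polynomial Approximations of
Vietoris--Rips Filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be any metric space with $N$ points. We prove that the inclusion of its
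Vietoris--Rips complex at scale $r$ into that at scale $2r$ factors up to
homotopy through a complex of dimension at most $4\log^2N$. Consequently, the
Rips barcode of $X$, in all degrees at once, has a $\sqrt2$-approximation by a
filtration with $N^{O(\log^2N)}$ simplices. The factor $\sqrt2$ is optimal,
since any smaller factor can require exponentially many simplices. We also show
that the least number of points of a Euclidean space carrying a \v Cech bar of
degree $k$ and death-to-birth ratio at least $\lambda$ is $\lambda^{k+o(k)}$.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a metric space with $N$ points, and let $\R(X)$ be its
Vietoris--Rips filtration. This filtration has $2^N-1$ simplices, and a basic
problem of computational topology is to replace it by a much smaller one with
nearly the same barcode. In \cite{sheehy:13a}, Sheehy constructs
$(1+\epsilon)$-approximations of linear size when the doubling dimension of $X$
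is bounded. For arbitrary $X$, Choudhary, Kerber and Raghvendra \cite{ckr:19a}
obtain polynomial size, but with an approximation factor that grows
polylogarithmically in $N$. If the factor is a large constant $c$, one may
combine Matou\v sek's embedding into $\ell_\infty$ \cite{matousek:96a} with the
cubical approximations of \cite{ckr:21a} to get size $\exp(N^{O(1/c)})$. As far
as we know, it has been open whether size $\exp(N^{o(1)})$ is possible for any
constant factor when all homological degrees are kept.

For $c<\sqrt2$ it is not. A flag complex can have exponentially large Betti
numbers \cite{adamaszek:14a}, and this gives metric spaces with exponentially
many bars equal to $[1,2)$, see Example \ref{ex:join}. The same barrier at
$\sqrt2$ appears in work of Lesnick and McCabe on subdivision bifiltrations
\cite{lesnick:24a}. We show that the size drops from exponential to
quasi-polynomial exactly at this barrier.

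Our first main result (Theorem \ref{thm:1}) says that the inclusion
$\R_r(X)\subseteq\R_{2r}(X)$ factors up to homotopy through a CW complex of
dimension at most $4\log^2N$. Thus, although bars occur in degrees linear in
$N$, a bar $[b,d)$ with $d>2b$ has degree at most $4\log^2N$. The closest
precedent we know is the topological Figiel--Lindenstrauss--Milman theorem of
Frick, Hosseini, Myzelev, Narnapatti and Vasileuski \cite{frick:26a}. It
concerns complexes with a free involution, and implies that a real projective
space triangulated with $N$ vertices has dimension $O(\log^2N)$
\cite[Corollary 2]{frick:26a}. Our result needs no symmetry, and its proof does
not use theirs.

As in \cite{aaf:18a,ammw:24a}, we regard points of a Rips complex as
probability measures on $X$. We thicken the complex to a sublevel set of a
mean-field free energy, that is, a quadratic form minus the entropy. We then
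bound the Morse indices of this function, in the manner of Andreotti and Frankel
\cite{andreotti:59a}. The bound rests on the familiar fact that a bounded kernel
has few large eigenvalues, cf.~\cite{frieze:99a}.

Our second main result (Theorem \ref{thm:2}) determines the factors $c$ for
which all Rips filtrations have $c$-approximations of subexponential size. They
are exactly the $c\geq\sqrt2$, and for these $N^{O(\log^2N)}$ simplices suffice.
There is a matching threshold for computation (Theorem \ref{thm:alg}). All bars
with $d>2b$ can be found exactly in quasi-polynomial time, whereas by a theorem
of Adamaszek and Stacho \cite{adamaszek:16a} it is NP-hard to detect a bar of
given degree with $d>\lambda b$ for any $\lambda<2$.

In \S\ref{sec:geom} we apply the same method to \v Cech filtrations in Euclidean
space. Bobrowski, Kahle and Skraba \cite{bks:17a} have shown that a bar $[b,d)$
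of degree $k$ needs at least $C(d/b)^k$ points, where $C>0$ depends on $k$ and
the ambient dimension. Random projection \cite{sheehy:14a} shows that
$d/b\geq1+\epsilon$ forces $k=O(\epsilon^{-2}\log N)$. We prove the
dimension-free inequality $N\geq(d/b)^{k-1}$, see Theorem \ref{thm:g}. This
replaces $\epsilon^{-2}$ by $\epsilon^{-1}$, and its exponential rate in $k$ is
optimal for every ratio $d/b$.

\section{Preliminaries}
\subsection{Rips and \v Cech complexes}
Unless stated otherwise, $X$ is a metric space with $N\geq2$ points. All
logarithms are natural. The \emph{Rips complex} $\R_r(X)$ consists of the
subsets of $X$ of diameter at most $r$. If $X\subset\RR^n$, the \emph{\v Cech
complex} $\C_r(X)$ consists of the subsets of $X$ lying in a closed Euclidean
ball of radius $r$. In this case the triangle inequality and Jung's theorem give
\begin{equation}\label{eqn:jung}
\C_{r/2}(X)\subseteq\R_r(X)\subseteq\C_{r/\sqrt2}(X).
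\end{equation}

Let
\[
\Delta=\Big\{x\in\RR^X\ \Big|\ x_v\geq0,\ \sum_v x_v=1\Big\}
\]
be the simplex of probability measures on $X$, and $\Delta^\circ$ its relative
interior. Tangent vectors to $\Delta^\circ$ are the $\xi\in\RR^X$ with
$\sum_v\xi_v=0$. We identify a simplicial complex on $X$ with the set of those
$x\in\Delta$ whose support $\supp x$ is a face.

We say that a continuous map $Y\to Z$ \emph{factors through dimension $D$} if it
is homotopic to a composition $Y\to W\to Z$ with $W$ a CW complex of dimension
at most $D$. Such a map is zero on $H_k$ for all $k>D$, with any coefficients.
The property is preserved under composition with arbitrary continuous maps on
either side.

\subsection{Barcodes and approximations}\label{sec:bars}
Fix a field $\KK$. A \emph{filtration} $\F=(\F_r)_{r\geq0}$ is an increasing
family of subcomplexes of a finite simplicial complex, in which every simplex
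has a first time of appearance. Its \emph{size} is its number of non-empty
simplices. The persistent homology $H_k(\F_r;\KK)$ is a direct sum of interval
modules. The corresponding intervals $[b,d)$, with $0\leq b<d\leq\infty$, are
the \emph{bars} of degree $k$, see e.g.~\cite{edelsbrunner:10a}. The rank of
$H_k(\F_r;\KK)\to H_k(\F_s;\KK)$ is the number of bars of degree $k$ with
$b\leq r\leq s<d$. There are at most as many bars of degree $k$ as
$k$-simplices, and matrix reduction finds them using a number of operations
cubic in the size.

For $c\geq1$, a filtration $\F$ is a \emph{$c$-approximation} of $\R(X)$ if in
every degree there is a partial matching between the bars of the two filtrations
such that
\begin{enumerate}
\item corresponding endpoints of matched bars differ by a factor of at most $c$;
\item every unmatched bar $[b,d)$ satisfies $d\leq c^2b$.
\end{enumerate}
In other words, on a logarithmic scale the barcodes have bottleneck distance at
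most $\log c$. Let $s_c(N)$ be the least integer such that the Rips filtration
of every $N$-point metric space has a $c$-approximation of at most that size.

The following example is standard.

\begin{ex}\label{ex:join}
Given a graph $G$, let $X_G$ be its vertex set, with distance $1$ between
adjacent vertices and $2$ between other distinct vertices. Then $\R_r(X_G)$ is
discrete for $r<1$, is the clique complex of $G$ for $1\leq r<2$, and is a
simplex for $r\geq2$. Hence all bars of degree $k\geq1$ equal $[1,2)$, and their
number is the $k$th Betti number of the clique complex.

Suppose that $N\geq10$, set $t=\lfloor N/5\rfloor$, and let $G$ be a complete
$t$-partite graph on $N$ vertices with parts of sizes $n_1,\ldots,n_t\geq5$. Its
clique complex is a join of $t$ discrete sets, and so a wedge of
$\prod_i(n_i-1)$ spheres of dimension $t-1$. We obtain at least $4^t$ bars
$[1,2)$ in degree $t-1$, cf.~\cite{adamaszek:14a}.
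\end{ex}

\subsection{Entropy and Morse theory}
The \emph{entropy} of $x\in\Delta$ is $h(x)=-\sum_v x_v\log x_v$. It is
continuous on $\Delta$, smooth on $\Delta^\circ$, and satisfies
$0\leq h\leq\log N$. At a point $x\in\Delta^\circ$ we will always write a
tangent vector as $\xi_v=\sqrt{x_v}\,y_v$ with $y\in\RR^X$. Then
\begin{equation}\label{eqn:entropy}
\Hess_x(-h)(\xi)=\sum_v\frac{\xi_v^2}{x_v}=|y|^2.
\end{equation}
Hessians are taken with respect to the affine structure of $\Delta$, so they are
defined at non-critical points as well. The \emph{index} of a quadratic form is
the largest dimension of a subspace on which it is negative definite.

Since $h$ is not smooth along the boundary of $\Delta$, we record the precise
form of Morse theory that we need.

\begin{lemma}\label{lemma:morse}
Let $\Phi:\Delta\to\RR$ be continuous, and smooth on $\Delta^\circ$. Assume that
$\Hess_x\Phi$ has index at most $D$ for every $x\in\Delta^\circ$. Then for all
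$a<a'$, the inclusion
\[
\{\Phi\leq a\}\subseteq\{\Phi<a'\}
\]
factors through dimension $D$.
\end{lemma}
\begin{proof}
Set $Y=\{\Phi\leq a\}$ and $\eta=(a'-a)/5$, and let $o$ be the barycenter of
$\Delta$. By uniform continuity there is $t\in(0,1)$ such that the maps
$g_s(x)=(1-s)x+so$ satisfy $\Phi(g_s(x))<a+\eta$ for all $x\in Y$ and
$0\leq s\leq t$. The inclusion in question is therefore homotopic to $g_t$, and
$g_t(Y)$ is a compact subset of $\Delta^\circ$.

The function $B(x)=-\sum_v\log x_v$ is positive and convex on $\Delta^\circ$,
and tends to infinity at the boundary. Choose $\epsilon>0$ with
$\epsilon B<\eta$ on $g_t(Y)$. By Sard's theorem applied to the gradient of
$\Phi+\epsilon B$, there is a linear function $\ell$ with $|\ell|<\eta$ on
$\Delta$ such that
\[
\Psi=\Phi+\epsilon B+\ell
\]
has only non-degenerate critical points on $\Delta^\circ$. Since $\Phi+\ell$ is
bounded, all sublevel sets of $\Psi$ are compact. Since $B$ is convex, all
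critical points of $\Psi$ have index at most $D$.

Pick a regular value $a''$ of $\Psi$ with $a+3\eta<a''<a+4\eta$, and set
$W=\{\Psi\leq a''\}$. By \cite[\S3]{milnor:63a}, $W$ has the homotopy type of a
CW complex with one $j$-cell for each critical point of index $j$ in $W$. This
complex has dimension at most $D$. On $g_t(Y)$ we have $\Psi<a+3\eta$, and on
$W$ we have $\Phi<a''+\eta<a'$. Hence $g_t(Y)\subseteq W\subseteq\{\Phi<a'\}$,
as required.
\end{proof}

\section{An Index Computation}\label{sec:index}
In this section and the next, we set
\[
D=\lfloor4\log^2N\rfloor.
\]

\begin{thm}\label{thm:1}
For every metric space $X$ with $N$ points and every $r\geq0$, the inclusion
$\R_r(X)\subseteq\R_{2r}(X)$ factors through dimension $D$.
\end{thm}

We first note what this means for barcodes.

\begin{cor}\label{cor:degree}
Every bar $[b,d)$ of $\R(X)$ of degree $k>D$ satisfies $d\leq2b$.
\end{cor}
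\begin{proof}
Otherwise the map $H_k(\R_b(X);\KK)\to H_k(\R_{2b}(X);\KK)$ would be non-zero,
contradicting Theorem \ref{thm:1}.
\end{proof}

\begin{cor}
Counting all degrees together, $\R(X)$ has at most $N^{D+1}$ bars $[b,d)$ with
$d>2b$.
\end{cor}
\begin{proof}
These bars have degree at most $D$, and $X$ has at most $N^{D+1}$ non-empty
subsets with at most $D+1$ elements.
\end{proof}

By Example \ref{ex:join}, both corollaries fail for large $N$ if $2$ is replaced
by any smaller number.

For the proof of the theorem, fix $r$ and let $A$ be the symmetric matrix,
indexed by $X$, with entries
\[
A_{uv}=\begin{cases}1&\text{if }\dist(u,v)>r,\\0&\text{otherwise.}\end{cases}
\]
For $x\in\Delta$, the number $(Ax)_v$ is the mass which $x$ puts outside the
closed ball of radius $r$ about $v$. Set
\[
E(x)=x^TAx.
\]
This is the probability that two independent samples from $x$ are at distance
greater than $r$. In particular, $\R_r(X)=\{E=0\}$. The following lemma is the
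only step of the proof that uses the triangle inequality.

\begin{lemma}\label{lemma:trim}
The inclusion $\R_r(X)\subseteq\R_{2r}(X)$ extends to a continuous map
\[
\tau:\{x\in\Delta\ |\ E(x)<1/2\}\to\R_{2r}(X).
\]
\end{lemma}
\begin{proof}
Define
\[
w_v(x)=x_v\cdot\max\Big\{0,\frac12-(Ax)_v\Big\}.
\]
If $E(x)<1/2$, then
\[
\sum_v w_v(x)\geq\sum_v x_v\Big(\frac12-(Ax)_v\Big)=\frac12-E(x)>0.
\]
Thus $\tau(x)=w(x)/\sum_v w_v(x)$ is a point of $\Delta$ depending continuously
on $x$. If $u,v\in\supp\tau(x)$, then the closed balls of radius $r$ about $u$
and $v$ both have $x$-mass greater than $1/2$. They therefore meet, and
$\dist(u,v)\leq2r$. This shows that $\tau(x)\in\R_{2r}(X)$. Finally, if
$x\in\R_r(X)$, then $(Ax)_v=0$ for all $v\in\supp x$, so $w(x)=x/2$ and
$\tau(x)=x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Set $\beta=\sqrt{D+1}$, so that $\beta>2\log N$, and consider
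\[
\Phi=\beta E-h.
\]
On $\R_r(X)$ we have $\Phi=-h\leq0$. Let $a'=\beta/2-\log N$, which is positive.
If $\Phi(x)<a'$, then $\beta E(x)<a'+\log N=\beta/2$. Hence
\begin{equation}\label{eqn:chain}
\R_r(X)\subseteq\{\Phi\leq0\}\subseteq\{\Phi<a'\}\subseteq\{E<1/2\}.
\end{equation}
By Lemma \ref{lemma:trim}, the inclusions \eqref{eqn:chain} followed by $\tau$
give the inclusion of $\R_r(X)$ in $\R_{2r}(X)$. By Lemma \ref{lemma:morse}, it
is now enough to show that $\Hess_x\Phi$ has index at most $D$ for each
$x\in\Delta^\circ$.

Let $S$ be the matrix with entries $S_{uv}=2A_{uv}-1\in\{1,-1\}$. A tangent
vector $\xi$ has coordinate sum zero, so
\[
\Hess_xE(\xi)=2\,\xi^TA\xi=\xi^TS\xi.
\]
Let $M$ be the symmetric matrix with entries $M_{uv}=\sqrt{x_ux_v}\,S_{uv}$.
Using \eqref{eqn:entropy}, we obtain
\[
\Hess_x\Phi(\xi)=|y|^2+\beta\,y^TMy.
\]
Suppose that this form is negative definite on a subspace of dimension $j\geq1$.
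By the min-max principle, $M$ then has at least $j$ eigenvalues smaller than
$-1/\beta$, counted with multiplicity. It follows that
\[
\frac{j}{\beta^2}<\tr M^2=\sum_{u,v}x_ux_vS_{uv}^2=1.
\]
Thus $j<\beta^2=D+1$, that is, $j\leq D$.
\end{proof}

\section{Approximation Results}
We can now locate the threshold for the function $s_c(N)$ of \S\ref{sec:bars}.

\begin{thm}\label{thm:2}
Let $N\geq10$. Over any field $\KK$,
\begin{align*}
s_c(N)&\geq4^{\lfloor N/5\rfloor}&&\text{if }1\leq c<\sqrt2,\\
s_c(N)&\leq N^{4\log^2N+2}&&\text{if }c\geq\sqrt2.
\end{align*}
\end{thm}

The first inequality only restates Example \ref{ex:join}; the new part is the
second. To prove it we discard all bars of degree greater than $D$. Passing to a
skeleton does not quite accomplish this, since it creates infinite bars in the
top degree. We avoid these by keeping only those top-dimensional simplices which
kill a homology class.

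\begin{lemma}\label{lemma:truncate}
There is a filtration $\F$ of size at most $N^{D+2}$, with
$\F_r\subseteq\R_r(X)$ for all $r$, whose bars are exactly the bars of $\R(X)$
of degree at most $D$.
\end{lemma}
\begin{proof}
List the $(D+1)$-simplices on $X$ in order of non-decreasing diameter. Select a
simplex if its boundary is not in the $\KK$-span of the boundaries of the
simplices before it. Let $\F_r$ consist of the $D$-skeleton of $\R_r(X)$ and the
selected simplices of diameter at most $r$. Every simplex of $\F$ has at most
$D+2$ vertices, which gives the bound on the size.

For each $r$, the boundaries of the selected simplices in $\F_r$ form a basis
for the space of $D$-dimensional boundaries of $\R_r(X)$. Since they span, the
inclusion $\F_r\subseteq\R_r(X)$ is an isomorphism on $H_k(-;\KK)$ for
$k\leq D$. Since they are independent, $H_k(\F_r;\KK)=0$ for $k>D$. These
inclusions commute with the maps of the two filtrations, and the lemma follows.
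\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Suppose that $c\geq\sqrt2$, and take $\F$ as in Lemma \ref{lemma:truncate}.
Match each bar of $\F$ with the same bar of $\R(X)$. The unmatched bars have
degree greater than $D$, so they satisfy $d\leq2b\leq c^2b$ by Corollary
\ref{cor:degree}. Hence $\F$ is a $c$-approximation.

Suppose instead that $c<\sqrt2$, and take the multipartite space of Example
\ref{ex:join}. Since $2>c^2$, none of its bars $[1,2)$ may be left unmatched. A
$c$-approximation therefore has at least $4^{\lfloor N/5\rfloor}$ bars, and at
least as many simplices.
\end{proof}

The same threshold governs the cost of finding long bars.

\begin{thm}\label{thm:alg}
Fix $\lambda\geq1$.
\begin{enumerate}
\item If $\lambda\geq2$, then all bars $[b,d)$ of $\R(X)$ with $d>\lambda b$, in
all degrees, can be computed exactly from the distance matrix of $X$ using
$N^{O(\log^2N)}$ comparisons and arithmetic operations.
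\item If $\lambda<2$, then it is NP-hard to decide, given $X$ and $k\geq1$,
whether $\R(X)$ has a bar $[b,d)$ of degree $k$ with $d>\lambda b$.
\end{enumerate}
\end{thm}
\begin{proof}
By Corollary \ref{cor:degree}, the bars in the first claim have degree at most
$D$. They are found by applying matrix reduction to the $(D+1)$-skeleton of
$\R(X)$, which has at most $N^{D+2}$ simplices.

For the second claim, we use the theorem of Adamaszek and Stacho
\cite{adamaszek:16a} that it is NP-hard to decide, given a graph $G$ and an
integer $k$, whether the $k$th homology of the clique complex of $G$ vanishes.
This holds even for complements of chordal graphs. Their clique complexes are
contractible or homotopy equivalent to wedges of spheres, so the coefficients
play no role. The case $k=0$ is easy, so we may assume $k\geq1$. By Example
\ref{ex:join}, the homology group is non-zero exactly when $\R(X_G)$ has a bar
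of degree $k$ with $d>\lambda b$.
\end{proof}

\begin{rem}
Quantum algorithms for persistent homology, beginning with \cite{lloyd:16a}, aim
at high degrees, where there are exponentially many simplices. Theorem
\ref{thm:alg} shows that for Rips bars with $d>2b$, any gain over classical
computation is at most quasi-polynomial in $N$.
\end{rem}

\begin{rem}
The thresholds $2$ and $\sqrt2$ above are exact, but we have not determined the
growth rates beyond them. The largest possible degree of a bar with $d>2b$ lies
between a constant multiple of $\log N$ (see Example \ref{ex:sphere}) and
$4\log^2N$. We do not know whether $s_c(N)$ is bounded by a polynomial for some
constant $c$.
\end{rem}

\section{Geometric Results}\label{sec:geom}
For subsets of Euclidean space we may use the variance in place of $E$. Its
Hessian is controlled by a trace rather than by a sum of squares of eigenvalues,
and this leads to a stronger bound.

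\begin{thm}\label{thm:g}
Let $X\subset\RR^n$ have $N$ points, let $m\geq1$ be an integer, and let $r>0$.
For every $\rho>N^{1/m}r$, the inclusion $\C_r(X)\subseteq\C_\rho(X)$ factors
through dimension $m$. In particular, every bar $[b,d)$ of degree $k\geq2$ in
the \v Cech filtration of $X$ satisfies
\[
N\geq(d/b)^{k-1}.
\]
\end{thm}
\begin{proof}
For $x\in\Delta$, set $\bar x=\sum_v x_vv$ and
\[
V(x)=\sum_v x_v|v-\bar x|^2=\sum_v x_v|v|^2-|\bar x|^2
=\min_{p\in\RR^n}\sum_v x_v|v-p|^2.
\]
The last expression shows that $V\leq r^2$ on $\C_r(X)$. Choose $\eta>0$ with
$N^{2/m}(r^2+2\eta)\leq\rho^2$, and set
\[
\Phi=\frac m2\log(V+\eta)-h,\qquad a=\frac m2\log(r^2+\eta),\qquad
a'=\frac m2\log(r^2+2\eta).
\]
Since $0\leq h\leq\log N$, we have
\begin{equation}\label{eqn:chain2}
\C_r(X)\subseteq\{\Phi\leq a\}\subseteq\{\Phi<a'\}\subseteq\{V<\rho^2\}.
\end{equation}

On $\{V<\rho^2\}$, the weights
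\[
w_v(x)=x_v\cdot\max\{0,\rho^2-|v-\bar x|^2\}
\]
have sum at least $\rho^2-V(x)>0$, and are supported in the ball of radius
$\rho$ about $\bar x$. Normalizing them gives a continuous map
$\tau:\{V<\rho^2\}\to\C_\rho(X)$. We have $\supp\tau(x)\subseteq\supp x$, so the
restriction of $\tau$ to $\C_r(X)$ is homotopic to the inclusion along straight
lines. By \eqref{eqn:chain2} and Lemma \ref{lemma:morse}, it remains to show
that $\Hess_x\Phi$ has index at most $m$ for each $x\in\Delta^\circ$.

Define $T:\RR^X\to\RR^n$ by $Ty=\sum_v y_v\sqrt{x_v}\,(v-\bar x)$. Then
$\tr(T^*T)=V(x)$, and for a tangent vector $\xi$ we have
\[
\Hess_xV(\xi)=-2\Big|\sum_v\xi_vv\Big|^2=-2|Ty|^2.
\]
Together with \eqref{eqn:entropy}, this gives
\[
\Hess_x\Phi(\xi)=|y|^2-\frac{m\,|Ty|^2}{V(x)+\eta}
-\frac m2\left(\frac{dV_x(\xi)}{V(x)+\eta}\right)^2.
\]
Suppose that this form is negative definite on a subspace of dimension $m+1$.
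Intersecting with the kernel of $dV_x$, we find a subspace of dimension $m$ on
which $|Ty|^2>|y|^2(V(x)+\eta)/m$ for all $y\neq0$. The positive semidefinite
operator $T^*T$ then has $m$ eigenvalues greater than $(V(x)+\eta)/m$. This
contradicts $\tr(T^*T)=V(x)$, and proves the first claim.

For the second claim, note that $b>0$ since $\C_0(X)$ is discrete. If
$d>N^{1/(k-1)}b$, choose $\rho$ strictly between these two numbers. Then
$\C_b(X)\subseteq\C_\rho(X)$ is non-zero on $H_k$, contradicting the first claim
with $m=k-1$.
\end{proof}

\begin{cor}
If $X\subset\RR^n$ has $N$ points, then every bar $[b,d)$ of $\R(X)$ of degree
$k\geq2$ satisfies $d\leq\sqrt2\,N^{1/(k-1)}b$.
\end{cor}
\begin{proof}
For any $\rho>N^{1/(k-1)}b/\sqrt2$, the inclusions \eqref{eqn:jung} give
\[
\R_b(X)\subseteq\C_{b/\sqrt2}(X)\subseteq\C_\rho(X)\subseteq\R_{2\rho}(X).
\]
The middle map is zero on $H_k$ by Theorem \ref{thm:g}, so $d\leq2\rho$.
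\end{proof}

\begin{ex}\label{ex:sphere}
Fix $\lambda>1$, and define $\theta\in(0,\pi/2)$ by $\sin\theta=1/\lambda$. By
a theorem of Rogers \cite{rogers:63a}, the unit sphere $S^k\subset\RR^{k+1}$ can
be covered by $\lambda^{k+o(k)}$ caps of angular radius $\theta$, as
$k\to\infty$. Let $X$ be the set of their centers. If $p\in S^k$ lies in the cap
about $v$, then
\[
|v-p\cos\theta|^2\leq1-\cos^2\theta=\lambda^{-2}.
\]
Hence for $1/\lambda\leq\rho<1$, the union of the closed balls of radius $\rho$
about the points of $X$ contains the sphere $\cos\theta\cdot S^k$ and misses the
origin. The class of this sphere is non-zero in the homology of each of these
unions. By the functorial nerve theorem \cite{bauer:23a}, the \v Cech filtration
of $X$ has a bar of degree $k$ containing $[1/\lambda,1)$. Combined with Theorem
\ref{thm:g}, this shows that the least number of Euclidean points carrying a
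\v Cech bar of degree $k$ with $d/b\geq\lambda$ is $\lambda^{k+o(k)}$.

Now take $\lambda=3$. By \eqref{eqn:jung}, the filtration $\R(X)$ has a bar of
degree $k$ containing $[2/3,\sqrt2)$, and this bar satisfies $d>2b$. So the
number $D$ in Theorem \ref{thm:1} cannot be replaced by any function that is
$o(\log N)$.
\end{ex}

Theorem \ref{thm:1} also applies to infinite metric spaces, with $N$ replaced by
a covering number. Here the faces of the Rips complex are the finite subsets of
diameter at most $r$.

\begin{prop}\label{prop:net}
Let $Z$ be a metric space covered by $N$ closed balls of radius $\epsilon$. Then
for all $r\geq0$, the inclusion $\R_r(Z)\subseteq\R_{2r+4\epsilon}(Z)$ factors
through dimension $\lfloor4\log^2N\rfloor$.
\end{prop}
\begin{proof}
Let $X$ be the set of centers, and choose a map $\pi:Z\to X$ moving each point
by at most $\epsilon$. For every face $\sigma$ of $\R_r(Z)$, the set
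$\sigma\cup\pi(\sigma)$ has diameter at most $r+2\epsilon$. The inclusion is
therefore contiguous, and hence homotopic, to the composition
\[
\R_r(Z)\xrightarrow{\ \pi\ }\R_{r+2\epsilon}(X)\subseteq\R_{2r+4\epsilon}(X)
\subseteq\R_{2r+4\epsilon}(Z).
\]
If $X$ is a single point we are done. Otherwise, apply Theorem \ref{thm:1} to
the middle map.
\end{proof}

\begin{cor}
Let $Z$ be a closed connected Riemannian $n$-manifold, and let $\FillRad(Z)$ be
its filling radius with $\ZZ/2$ coefficients. If $\epsilon<\FillRad(Z)/2$, then
at least $e^{\sqrt n/2}$ balls of radius $\epsilon$ are needed to cover $Z$.
\end{cor}
\begin{proof}
Lim, M\'emoli and Okutan \cite[\S9]{lim:24a} show that the map
\[
H_n(\R_r(Z);\ZZ/2)\to H_n(\R_s(Z);\ZZ/2)
\]
is non-zero whenever $0<r<s<2\FillRad(Z)$. For small $r>0$ we may take
$s=2r+4\epsilon$. If $N$ balls cover $Z$, Proposition \ref{prop:net} then gives
$n\leq4\log^2N$.
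\end{proof}

\end{document}
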